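\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,fullpage,hyperref}

\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{conj}[thm]{Conjecture}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\newcommand{\nc}{\newcommand}
\nc{\bC}{\mathbb{C}}\nc{\bZ}{\mathbb{Z}}\nc{\bQ}{\mathbb{Q}}\nc{\bE}{\mathbb{E}}\nc{\bV}{\mathbb{V}}
\nc{\cC}{\mathcal{C}}\nc{\cD}{\mathcal{D}}\nc{\cE}{\mathcal{E}}\nc{\cF}{\mathcal{F}}
\nc{\cG}{\mathcal{G}}\nc{\cI}{\mathcal{I}}\nc{\cL}{\mathcal{L}}\nc{\cM}{\mathcal{M}}
\nc{\cO}{\mathcal{O}}\nc{\cT}{\mathcal{T}}\nc{\cX}{\mathcal{X}}
\nc{\fg}{\mathfrak{g}}\nc{\fj}{\mathfrak{j}}\nc{\fk}{\mathfrak{k}}\nc{\fl}{\mathfrak{l}}
\nc{\fm}{\mathfrak{m}}\nc{\fn}{\mathfrak{n}}\nc{\fq}{\mathfrak{q}}\nc{\fs}{\mathfrak{s}}
\nc{\ft}{\mathfrak{t}}\nc{\fu}{\mathfrak{u}}\nc{\fz}{\mathfrak{z}}\nc{\fZ}{\mathfrak{Z}}
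\nc{\sV}{\mathsf{V}}\nc{\sW}{\mathsf{W}}
\nc{\hg}{\widehat{\mathfrak{g}}}\nc{\hU}{\widehat{U}}\nc{\LG}{\check{G}}
\nc{\gmod}{\hg\text{-}\mathrm{mod}}
\nc{\Ad}{\mathrm{Ad}}\nc{\Av}{\mathrm{Av}}\nc{\Aut}{\mathrm{Aut}}\nc{\End}{\mathrm{End}}
\nc{\Ext}{\mathrm{Ext}}\nc{\Ind}{\mathrm{Ind}}\nc{\crit}{\mathrm{crit}}\nc{\td}{\mathrm{d}}
\nc{\gr}{\operatorname{gr}}\nc{\Spec}{\operatorname{Spec}}\nc{\Sym}{\operatorname{Sym}}
\nc{\vac}{|0\rangle}

\begin{document}

\begin{abstract}
To an oper on the punctured disk, Frenkel and Gaitsgory attach the category of critical level Kac--Moody modules with that central character. They conjecture that this categorical representation of the loop group depends only on the underlying connection. We prove the conjecture for every irreducible connection and every simple simply connected group. More precisely, we identify the category with twisted $D$-modules on the quotient of the loop group by a subgroup of Yu's type, which is read off from the irregular part of the connection. For an arbitrary oper, we recover the irregular part from the types contained in any nonzero module with that central character. Epipelagic representations and $\theta$-connections are a special case.
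\end{abstract}

\title{Local Geometric Langlands for Irreducible Connections and Supercuspidal Representations}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle
\tableofcontents

\section{Introduction}
In the de Rham form of the local Langlands correspondence, the supercuspidal parameters are the irreducible connections on the punctured formal disk. All of them are irregular. Frenkel and Gaitsgory \cite{FG2} proposed a categorical representation of the loop group for each connection, built from Kac--Moody modules and an auxiliary oper structure. Supercuspidal representations of $p$-adic groups are built quite differently, by compact induction \cite{Yu,RY}.

In this article we prove that the two constructions agree for all irreducible connections. We begin by recalling the problem.

\subsection{Opers and supercuspidal representations}
\subsubsection{}
Let $G$ be a simple simply connected complex group, with loop group $LG$ and dual group $\LG$. Let $\hg$ be the affine Kac--Moody algebra at the critical level, and $\fZ$ the center of its completed enveloping algebra $\hU$. By the Feigin--Frenkel theorem, $\fZ$ is the algebra of functions on $\LG$-opers on $D^\times=\Spec\bC(\!(t)\!)$. For an oper $\chi$, let $\gmod_\chi$ be the abelian category of smooth modules on which $\fZ$ acts through $\chi$. It has an action of $LG$ of Harish-Chandra type.

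\begin{conj}[{\cite[Introduction]{FG2}}]\label{c:FG}
The $LG$-category $\gmod_\chi$ depends only on the connection underlying $\chi$.
\end{conj}

This is the statement that makes $\gmod_\chi$ a Langlands correspondence for connections rather than for opers.

\subsubsection{}
For opers regular on the disk, Raskin and Yang \cite{RaY} identified the category with Hecke eigenmodules on the affine Grassmannian, completing a program begun in \cite{FG1,FG2}. There are results for tame ramification in \cite{FG3}. For irregular opers, the slope is related to the Moy--Prasad depth by Chen--Kamgarpour \cite{CK} and Yang \cite{Ya1}. We know of no irregular connection for which Conjecture \ref{c:FG} had been proved.

\subsubsection{}
Extending work of Zhu \cite{Zhu}, Chen and Yi \cite{CY} matched $\theta$-connections with epipelagic automorphic data, under conditions on the grading. The local part of their proof compares an epipelagic character with the opers on an irreducible connection of slope $1/m$. Yi \cite{Yi} then conjectured that the module induced from a Yu type has as its central support the set of opers on one irreducible connection. He proved this in the isoclinic case, where the leading term is regular semisimple. He also suggested approaching Conjecture \ref{c:FG} through compact induction, and posed the isoclinic case as a goal.

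\subsection{The correspondence for irreducible connections}
Let $\sigma$ be an irreducible $\LG$-connection on $D^\times$. Its irregular part $\psi$ defines a compact open subgroup $K\subset LG$ and a character of its Lie algebra $\fk$, see \S\ref{ss:corr}. Let $\cD_\sigma^\heartsuit$ be the abelian category of $D$-modules on $LG/K$, twisted by the critical level and by this character. It is the categorical analog of a compactly induced representation, and its definition involves no oper.

\begin{thm}[Theorem \ref{t:main}, Corollary \ref{c:iff}]\label{t:intro}
For every oper structure $\chi$ on $\sigma$, the functor
\[
\cD_\sigma^\heartsuit\longrightarrow\gmod_\chi,\qquad \cF\mapsto\Gamma(LG/K,\cF)\otimes_{\fZ}\bC_\chi
\]
is an $LG$-equivariant equivalence. In particular, Conjecture \ref{c:FG} holds for all irreducible connections. Conversely, the $LG$-category $\gmod_\chi$ determines $\sigma$.
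\end{thm}

The proof rests on a result valid for all opers. In \S\ref{ss:polar} we attach to a \emph{polar datum} a pro-nilpotent subalgebra $\fj_0\subset\hg$, a character $\psi$ of it, and an irregular class $[\psi]$.

\begin{thm}[Corollary \ref{c:types}]\label{t:intro types}
Let $\chi$ be any oper and $0\neq M\in\gmod_\chi$. After extension of scalars there is a polar datum with $H^*(\fj_0,M\otimes(-\psi))\neq0$. For every such datum, $[\psi]$ is the irregular class of $\chi$.
\end{thm}

\begin{rem}\mbox{}
\begin{itemize}
\item[(i)] Theorem \ref{t:intro} allows any slope and any chain of twisted Levi subgroups. In particular, $\sigma$ need not be isoclinic.
\item[(ii)] We also prove that the central support of $\Ind_\fk^{\hg}\psi$ consists of all opers on $\sigma$. This gives parts (i) and (iii) of \cite[Conjecture 1]{Yi} for Yu data whose smallest twisted Levi subgroup is a torus.
\item[(iii)] Theorem \ref{t:intro types} extends the comparison of depth and slope to the whole irregular part. Its semiclassical counterpart is the polar partition of Ng\^o and Yun \cite{NY}, from whom we take the term polar datum.
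\end{itemize}
\end{rem}

\subsection{Idea of proof}
When the irregular part involves only integral powers of $t$, one can compute the action of the center on Wakimoto modules, cf.\ \cite{FFT,Fe}. An irreducible connection has no Borel reduction, so there is no such module. We apply the Wakimoto construction to the vertex algebra instead, after adjoining a root of the coordinate. We give the vertex algebra a filtration, defined by the pole orders of $\psi$, for which the Wakimoto homomorphism is an isomorphism on associated graded algebras. Although the homomorphism is not Galois invariant, the filtration is. The resulting estimates therefore apply to twisted modules, and they determine the central support exactly.

The existence of types follows the exhaustion arguments of Kim and Fintzen \cite{Kim,Fi}, with Fourier transforms as in \cite{Ya1}. Using types to prove essential surjectivity is the strategy of \cite{RaY}. Yang \cite{Ya2} has announced a general theory of induction from twisted Levi subgroups, partly joint with Dhillon and Varshavsky, and we expect \S\ref{s:types} to overlap with it.

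It remains to prove exactness. The filtration turns $\hU$ into a Weyl algebra over a commutative ring, as in Skryabin's theorem \cite{Sk}. Right exactness then follows using the renormalized operators of \cite{FG1}. For left exactness we show that subvarieties of $LG/K$ are never tangent, to leading order, to the commutative directions.

\subsection{Applications}
For every stable inner grading, we identify the category attached to a $\theta$-connection at $\infty$ with the categorical epipelagic representation. We also compute all equivariant functors between the compactly induced categories, and recover $\Aut(\sigma)$ from them.

\subsection{Future directions}
We do not prove Conjecture \ref{c:FG} for reducible connections. Theorem \ref{t:intro types} suggests that this case reduces to the tame case for twisted Levi subgroups. It would also be interesting to use Theorem \ref{t:intro} as the local input to a global equivalence with supercuspidal ramification.

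\subsection{Organization of the article}
In \S\ref{s:setup} we fix notation and state the main theorem. Central supports are computed in \S\ref{s:center}, and types are constructed in \S\ref{s:types}. In \S\ref{s:modules} we describe the equivariant modules attached to an irreducible connection. We prove exactness in \S\ref{s:exact} and the main theorem in \S\ref{s:proof}. The applications are in \S\ref{s:app}.

\section{Set up}\label{s:setup}
Fix a maximal torus $T\subset G$ with Weyl group $W$. The Killing form $(\ ,\ )$ identifies $\fg$ with $\fg^*$ and $\ft$ with $\check\ft$. We will need to extend scalars, so $k$ denotes an algebraically closed field containing $\bC$. Put $F=k(\!(t)\!)$, and let $\gamma$ be the automorphism $t^a\mapsto e^{2\pi ia}t^a$ of $\overline F$.

\subsection{Irregular classes}
By \cite[\S9]{BV}, a $\LG$-connection over $F$ is equivalent over $\overline F$ to
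\[
\td-(\psi+C)\frac{\td t}{t},\qquad \psi=\sum_{a\in\bQ_{<0}}\psi_at^a,
\]
where the sum is finite, $\psi_a\in\check\ft$, and $C\in\check\fg$ commutes with all $\psi_a$. The $W$-orbit $[\psi]$ is the \emph{irregular class}. By the structure of the differential Galois group \cite[\S2]{Ka}, connections correspond to conjugacy classes of pairs $(\psi,\mu)$, where the formal monodromy $\mu\in\LG$ satisfies $\Ad_\mu\psi=\gamma\psi$. The class $[\psi]$ records the action of the exponential torus. Hence a connection for a parabolic subgroup has the same class as its Levi quotient.

\begin{lem}\label{l:irr}
Let $\sigma$ be irreducible of class $[\psi]$. Then no root vanishes on $\psi$, and the element $w\in W$ with $w\psi=\gamma\psi$ is elliptic. Every connection of class $[\psi]$ is isomorphic to $\sigma$, and $\Aut(\sigma)=\check T^w$.
\end{lem}
\begin{proof}
The centralizer of a nontrivial torus or unipotent element lies in a proper parabolic subgroup. So the centralizer of $(\psi,\mu)$ is finite. It contains the unipotent part of $\mu$, which is therefore trivial. The centralizer of $\psi$ is a Levi subgroup on which $\mu$ has finitely many fixed points, so it is a torus \cite[\S10]{St}, and $w$ is elliptic. All lifts of an elliptic element are $\check T$-conjugate.
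\end{proof}

\subsection{Polar data}\label{ss:polar}
A \emph{frame} is an element $g\in G(\overline F)$ with $\gamma(g)=\theta g$ for some $\theta\in G(k)$ of finite order. Every frame is $t^xg'$ for a rational cocharacter $x$ and some $g'\in G(F)$. We use $\Ad_g$ to identify $\fg(F)$ with
\[
\cL=\widehat{\bigoplus_{a\in\bQ}}\,\cL_a,\qquad \cL_a=\{Xt^a\mid \Ad_\theta X=e^{2\pi ia}X\},
\]
and $LG$ with the corresponding subgroup of $G(\overline F)$. Write $\langle X,Y\rangle$ for the constant term of $(X,Y)$. This pairing identifies $\cL$ with its dual, and $\hg$ becomes the extension of $\cL$ with cocycle $-\frac12\langle t\partial_tX,Y\rangle$. It is thus split over the parahoric subgroup $P=G^\theta\exp\cL_{>0}$. We fix $m\geq1$ with $\theta^m=1$.

A \emph{polar datum} $(g,\psi)$ is a frame together with an element $\psi=\sum_{a<0}\psi_at^a\in\cL$ whose coefficients are semisimple and commute. Replacing it by $(hg,\Ad_h\psi)$ with $h\in G(k)$ changes none of the subgroups of $LG$ defined below. So we may assume $\psi_a\in\ft$, which defines $[\psi]$. Since $\gamma\psi\in W\psi$, the exponents of $\psi$ lie in $|W|^{-1}\bZ$.

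Let $L$ be the centralizer of $\psi$ in $G$. For a root $\alpha$ outside $L$, let $r_\alpha>0$ be the pole order of $\alpha(\psi)$. Put $\fg^0=\fl$ and $\fg^r=\bigoplus_{r_\alpha=r}\fg_\alpha$ for $r>0$. The sum $\fg^{\leq r}$ is the Levi subalgebra centralizing all $\psi_a$ with $a<-r$. Hence the $\fg^r$ are $\theta$-stable and mutually orthogonal, and
\begin{equation}\label{e:bracket}
[\fg^r,\fg^{r'}]\subset\fg^r\quad(r'<r),\qquad[\fg^r,\fg^r]\subset\fg^{\leq r}.
\end{equation}
Decompose $\cL_a=\bigoplus_r\cL^r_a$ accordingly. For $s\geq0$ such that $\psi_a=0$ whenever $a\geq-s$, put
\[
\fj_s(\psi)=\cL^0_{>s}\oplus\bigoplus_{r>0}\cL^r_{>r/2},\qquad
\fu(\psi)=\cL^0_{>0}\oplus\bigoplus_{r>0}\cL^r_{\geq r/2},\qquad H(\psi)=L^\theta\exp\fu(\psi).
\]
These are loop group versions of the subgroups in \cite{Yu}. The functional $\psi$ is an $H(\psi)$-invariant character of $\fj_s(\psi)$. We write $\fq=\bigoplus_{r>0}\cL^r$ and $\fq(0)=\bigoplus_{r>0}\cL^r_{r/2}$. The form $\psi([\ ,\ ])$ on $\fq(0)$ is symplectic.

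\subsection{Loop group actions}
We use the following standard facts from \cite{FG2,FG3,Be,Ra}. There is a DG category $\cC$ with a strong action of $LG$ at the critical level, compactly generated by the modules induced from congruence subalgebras. It has a right complete $t$-structure compatible with filtered colimits. Its bounded below part is the bounded below derived category of smooth $\hg$-modules. The actions of $LG$ and $\fZ$ commute \cite[Theorem 11.18.1]{Ra}.

Let $N=\exp\fn$ be a pro-unipotent compact open subgroup. The central extension of $LG$ splits uniquely over $N$, so this splitting is independent of frames. For a character $\phi$ of $\fn$, the equivariant objects form the full subcategory $\cC^{\fn,\phi}$ generated by $\Ind_\fn^{\hg}\phi$. This module also generates its connective part under colimits and extensions. Its heart consists of the modules on which $X\mapsto X-\phi(X)$ integrates to $N$. The inclusion has a continuous right adjoint $\Av^{\fn,\phi}$.

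We say that $M\in\cC$ \emph{contains} a pair $(\fn,\phi)$ defined over $k$ if $\Av^{\fn,\phi}(M_k)\neq0$. For a module this means
\[
\Ext^*(\Ind_\fn^{\hg}\phi,M_k)=H^*(\fn,M_k\otimes(-\phi))\neq0.
\]
Containment passes to open subalgebras of $\fn$. We say that $M$ contains a polar datum if it contains $(\fj_0(\psi),\psi)$.

For categories, $\Ind_H^{LG}$ means $D_\crit(LG)\otimes_{D(H)}(-)$. An object of a module category over $D$-modules on a variety, or on $LG/H$, vanishes if its $!$-fibers at all field-valued points vanish.

\subsection{The Langlands correspondence}\label{ss:corr}
Let $\sigma$ be irreducible over $\bC$, with $\psi,w$ as in Lemma \ref{l:irr}. Choose a lift $\theta\in N_G(T)$ of $w$, and a frame for $\theta$ in which $\exp\cL_{>0}$ corresponds to a subgroup of $G[\![t]\!]$. Then $L=T$ and $\Pi=T^\theta$ is finite. Lifts of $w$ are $T$-conjugate, so over any $k$ the pairs $(\fj_0,\psi)$ of class $[\psi]$ form a single $LG(k)$-orbit.

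A symplectic representation of a finite abelian group has an invariant Lagrangian. Choose a $\Pi$-stable Lagrangian in each $\cL^r_{r/2}$, $r>0$, and let $\ell$ be their sum. Put
\[
\fk=\fj_0(\psi)\oplus\ell,\qquad K^+=\exp\fk,\qquad K=\Pi K^+,\qquad\bV=\Ind_\fk^{\hg}\psi.
\]
Let $\cD_\sigma$ be the DG category of right $D$-modules on $LG/K$, twisted by the critical level and by $\psi$. Let $I\subset\fZ$ be the annihilator of $\bV$, and $A=\fZ/I$. Global sections on $LG/K$ are computed by convolution with $\bV$, so $\fZ$ acts on them through $A$.

\begin{thm}\label{t:main}\mbox{}
\begin{itemize}
\item[(i)] The algebra $A$ is a polynomial ring and equals $\End(\bV)$. The $\bC$-points of $\Spec A$ are exactly the opers with underlying connection $\sigma$.
\item[(ii)] The functor $\cF\mapsto\Gamma(LG/K,\cF)\otimes_{A\otimes A}A$ is an $LG$-equivariant equivalence from the category of objects of $\cD_\sigma^\heartsuit$ with an action of $A$ to the category of smooth $\hg$-modules killed by $I$.
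\end{itemize}
\end{thm}

Letting $A$ act through a character gives the equivalence of Theorem \ref{t:intro}.

\section{Central supports}\label{s:center}
In this section $(g,\psi)$ is an arbitrary polar datum.

\subsection{A filtration on the enveloping algebra}
Fix a rational number $0<\epsilon<1/(2m\dim G)$. For $X\in\fg^r$ put $c(X)=r/2$ if $r>0$, and $c(X)=\epsilon$ if $r=0$. Call the elements of the spaces $\cL^r_a$ homogeneous, and set
\[
\deg(Xt^a)=c(X)-a.
\]
Degrees lie in a discrete subgroup of $\bQ$. The part of $\cL$ of negative degree is $\fj_0$, and the part of degree zero is $\fq(0)$. By \eqref{e:bracket},
\begin{equation}\label{e:gain}
\deg[X,Y]\leq\deg X+\deg Y-\epsilon.
\end{equation}
Since $\psi([X,Y])=\langle[\psi,X],Y\rangle$, we also have
\begin{equation}\label{e:psi}
\psi([\cL^r_a,\cL^{r'}_b])=0\quad\text{unless }r=r'>0\text{ and }a+b\leq r.
\end{equation}
For homogeneous $X,Y$, put $\omega(X,Y)=\psi([X,Y])$ if $\deg X+\deg Y=0$, and $\omega(X,Y)=0$ otherwise. This form vanishes on $\cL^0$, and for $r>0$ it pairs $\cL^r_a$ perfectly with $\cL^r_{r-a}$.

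Put $\tilde X=X-\psi(X)\in\hU$. Let $\hU_{\leq d}$ be the closed span of the products $\tilde X_1\cdots\tilde X_p$ with $\sum\deg X_i\leq d$. The cocycle pairs only elements whose degrees have positive sum. Hence
\begin{equation}\label{e:weyl}
[\tilde X,\tilde Y]\equiv\omega(X,Y)\mod\hU_{<\deg X+\deg Y}.
\end{equation}
So ordered products suffice to span $\hU_{\leq d}$. In particular, $\hU_{<0}$ kills the generator of $\Ind_{\fj_0}^{\hg}\psi$.

\subsection{A filtration on the vertex algebra}
Let $V$ be the critical affine vertex algebra and $\fz$ its center. Let $\bE=k[z^{\pm1/m}]$, a commutative vertex algebra with derivation $\partial_z$, and put $\sV=V\otimes\bE$. For $X\in\fg$ put
\[
\tilde X=X_{(-1)}\vac-z^{-1}(\psi(z),X)\vac\in\sV.
\]
Give $z$ degree $-1$ and $\tilde X_{(n)}$ degree $c(X)-n$. Filter $\sV$ by the degrees of monomials in these operators applied to $\vac$. By \eqref{e:bracket} and \eqref{e:psi}, the commutation relations of the $\tilde X_{(n)}$ do not raise degree. So the ordered monomials in negative modes, multiplied by powers of $z$, form a basis adapted to the filtration. We write $\deg B$ for the filtration degree of $B\in\sV$.

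Through the frame, smooth $\hg$-modules are $\theta$-twisted $V$-modules \cite{Li}. Extending $\bE$-linearly, each $B\in\sV$ gives a field $B(z)=\sum_eB[e]z^e$ with $B[e]\in\hU$. For $B\in\fz$ this is the usual central field. Indeed, $G(F)$ fixes $\fZ$, and the twisted fields in the frame $t^x$ are obtained from the untwisted ones by Li's operator $\Delta$. This operator is an exponential in the modes $x_{(n)}$ with $n\geq0$, so it fixes $\fz$.

\begin{lem}\label{l:modes}
We have $B[e]\in\hU_{\leq\deg B+e}$ for all $B\in\sV$.
\end{lem}
\begin{proof}
The claim is clear on $\bE\vac$. We use induction on conformal weight, and take an ordered monomial $B=\tilde X_{(n)}B'$ with $n<0$ and $Xt^a\in\cL$ homogeneous. Write $\tilde X_b=\widetilde{Xt^b}$. The twisted Borcherds identity reads
\begin{multline*}
\sum_{j\geq0}\binom ajz^{-j}(\tilde X_{(n+j)}B')(z)\\
=\sum_{j\geq0}(-1)^j\binom nj\Big(z^{j-a}\tilde X_{a+n-j}B'(z)-(-1)^nz^{n-j-a}B'(z)\tilde X_{a+j}\Big).
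\end{multline*}
For the scalar part of $\tilde X$ this is the Leibniz rule. By induction, the coefficient of $z^e$ in each term on the right lies in $\hU_{\leq d+e}$, where $d=\deg B'+c(X)-n=\deg B$. For $j\geq1$, the vector $z^{-j}\tilde X_{(n+j)}B'$ has degree at most $d$ and smaller weight than $B$. The remaining term is $B(z)$.
\end{proof}

\subsection{The Wakimoto homomorphism}
Choose a Borel subgroup containing $T$ for which all the $\fg^{\leq r}$ are standard. Let $U$ be the unipotent radical of the standard parabolic with Levi subgroup $L$. Let $M_U$ be the $\beta\gamma$-system with generators $a_\beta,a_\beta^*$ indexed by the roots of $U$, and $V_L$ the critical vertex algebra of $\fl$. By \cite[Theorem 6.3.1]{Fr}, there is a $T$-equivariant homomorphism $\rho:V\to M_U\otimes V_L$ of the form
\begin{equation}\label{e:wak}
\rho(X)=\sum_\beta{:}P_X^\beta(a^*)a_\beta{:}+\sum_\beta Q_X^\beta(a^*)\partial a^*_\beta+R_X(a^*).
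\end{equation}
Here the polynomials $P_X^\beta$ give the vector field of $X$ on the big cell $U$ of the partial flag variety, in exponential coordinates. The term $R_X(u)$ is the $\fl$-component of $\Ad_u^{-1}X$, viewed in $V_L$.

Let $\pi$ be the algebra of differential polynomials in $b\in\ft^*$. For a standard Levi subalgebra $\fl'$, the ordinary Wakimoto homomorphism is injective and identifies the center with a subalgebra $\fz_{\fl'}\subset\pi$. This subalgebra is freely generated, as a differential algebra, by the coefficients $S_j$ of the canonical form of the oper $\partial+p_{-1}^{\fl'}-b$, where $p_{-1}^{\fl'}$ is the principal nilpotent of the dual Levi subalgebra. See \cite[Chapters 7--8]{Fr}; this also fixes our normalization of the Feigin--Frenkel isomorphism. Each $S_j$ is homogeneous of conformal weight $d_j$. Modulo derivatives it equals $p_j(b)$, where the $p_j$ are basic invariants of the Weyl group of $\fl'$.

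Composing $\rho$ with the ordinary Wakimoto homomorphism of $\fl$ gives that of $\fg$. Indeed, in the Borel case \eqref{e:wak} is determined by $P$ and $R$: weights force $Q=0$ for the Chevalley generators $e_i$, and leave one constant for each $f_i$, which is fixed by the level. Thus $\rho|_\fz$ is the inclusion $\fz\subset\fz_\fl$. On opers, it replaces $p_{-1}^\fl$ by $p_{-1}^\fg$.

Filter $\sW=M_U\otimes V_L\otimes\bE$ in the same way as $\sV$, with
\[
\deg a_\beta=1+r_\beta/2,\qquad\deg a^*_\beta=-r_\beta/2,\qquad\deg\tilde X=1+\epsilon\quad(X\in\fl).
\]
The $n$-th mode of a generator $B$ has degree $\deg B-n-1$. By induction and the Borcherds identity, $\deg(B_{(n)}B')\leq\deg B+\deg B'-n-1$ for all $B,B'\in\sW$. Filter $\pi\otimes\bE$ likewise, with $\deg\tilde X=1+\epsilon$ for $X\in\ft$.

\begin{lem}\label{l:isometry}
The maps $\rho:\sV\to\sW$ and $\fz_\fl\otimes\bE\to\pi\otimes\bE$ preserve degrees exactly. For $X\in\fl$ we have $\deg(\rho(\tilde X)-\tilde X)\leq1$.
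\end{lem}
\begin{proof}
The $Q$-terms have degree less than $1$. For $X\in\fl$ we have $R_X=X$, and the $P$-terms are multiples of ${:}a_\beta^*a_{\beta'}{:}$ with $r_\beta=r_{\beta'}$. This proves the last assertion.

Let $X\in\fg_\alpha$ with $\alpha$ outside $L$. We compare each term of \eqref{e:wak} with $\deg\tilde X=1+r_\alpha/2$. If three or more roots outside $L$ sum to zero, the pole order of each is at most the maximum of the others, and hence less than their sum.

A $P$-term $a^*_{\beta_1}\cdots a^*_{\beta_p}a_\beta$ has $\beta=\alpha+\sum\beta_i$. Its degree $1+(r_\beta-\sum r_{\beta_i})/2$ is less than $1+r_\alpha/2$ unless $p=0$.

An $R$-term is a multiple of $a^*_{\beta_1}\cdots a^*_{\beta_p}Y$, with $p\geq1$ and $Y=[e_{\beta_1},[\dots[e_{\beta_p},X]]]\in\fl$. Write $Y=\tilde Y+z^{-1}(\psi,Y)$. The first summand contributes degree less than $1+\epsilon$. The second vanishes unless $\alpha+\sum\beta_i=0$, and then it is a multiple of $z^{-1}\beta_1(\psi)$. It contributes degree at most $1+(r_{\beta_1}-\sum_{i\geq2}r_{\beta_i})/2$. This is less than $1+r_\alpha/2$ unless $p=1$.

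So, up to nonzero constants and lower degree, $\rho$ sends $\tilde e_\beta$ to $a_\beta$ and $\tilde e_{-\beta}$ to $z^{-1-r_\beta}a_\beta^*$. Order the basis monomials by the sum of their mode indices. Then $\gr\rho$ is triangular with diagonal entries in $\bE^\times$, so it is an isomorphism.

For the second map, $\psi$ is central in $\fl$, so the automorphism $X\mapsto\tilde X$ reduces us to $\psi=0$. If $B$ has weight $n$ and PBW degree $p$, then $\deg(z^eB)=n-e+\epsilon p$ on both sides. The map $\fz_\fl\to\pi$ preserves weight. It preserves PBW degree because its symbol, the Chevalley restriction on jets, is injective.
\end{proof}

\begin{lem}\label{l:dense}
The subalgebra $\fz\otimes\bE$ is dense in $\fz_\fl\otimes\bE$: each element of the latter can be approximated up to an error of arbitrarily negative degree.
\end{lem}
\begin{proof}
It suffices to treat one step $\fg^{\leq r}\supset\fg^{<r}$ of the chain of Levi subalgebras, inside $\pi\otimes\bE$. Let $S_i,p_i$ and $S_j',p_j'$ be the generators and invariants for these two subalgebras. Let $\tau$ be the substitution $b\mapsto b-\sum_{a<-r}\psi_az^{a-1}$. It preserves both centers tensored with $\bE$, since the shift is central in $\fg^{\leq r}$.

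For $S\in\pi$ of weight $d$, put $\hat S=z^{d(1+r)}\tau S$. This operation is multiplicative. With $D=z\partial$, which does not raise degree, we have
\begin{equation}\label{e:hat}
\widehat{\partial S}=z^r\big(D-d(1+r)\big)\hat S.
\end{equation}
For $X\in\ft$, the element $\hat X-(\psi_{-r},X)$ has negative degree. Therefore so do
\[
x_j=\hat S_j'-p_j'(\psi_{-r}),\qquad y_i=\hat S_i-p_i(\psi_{-r}).
\]
Let $\mathfrak a$ be the ideal generated by $z^r$ and all $D^nx_j$ in the algebra $R=k[z^r,D^nx_j]$. It is stable under $D$. Write $S_i$ as a differential polynomial in the $S_j'$. By \eqref{e:hat},
\[
y_i\equiv\sum_jJ_{ij}x_j\mod\mathfrak a^2+kz^r,
\]
where $J$ is the Jacobian matrix of the $p_i$ with respect to the $p_j'$ at $\psi_{-r}$. It is invertible, because $\fg^{<r}$ is the centralizer of $\psi_{-r}$ in $\fg^{\leq r}$. So $k[z^r,D^ny_i]$ surjects onto $R/\mathfrak a^p$ for all $p$. The degree of $\mathfrak a^p$ tends to $-\infty$, and $R$ spans $\fz_{\fg^{<r}}\otimes\bE$ over $\bE$. The lemma follows.
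\end{proof}

\subsection{The action of the center}
The \emph{central support} of a cyclic module is the spectrum of the quotient of $\fZ$ by its annihilator.

\begin{prop}\label{p:support}
Every field-valued point of the central support of $\Ind_{\fj_0}^{\hg}\psi$ is an oper of irregular class $[\psi]$.
\end{prop}
\begin{proof}
After enlarging $k$, such a point is a differential homomorphism $\chi:\fz\otimes\bE\to k(\!(z^{1/m})\!)$. By Lemma \ref{l:modes}, $\chi(B)$ has a pole of order at most $\deg B$. By Lemmas \ref{l:isometry} and \ref{l:dense}, $\chi$ extends by continuity to a differential homomorphism on $\fz_\fl\otimes\bE$ with the same bound. The extension is an $\check\fl$-oper $\eta$ over $k(\!(z^{1/m})\!)$.

Let $\tilde S_j$ be the image of the generator $S_j\in\fz_\fl$ under $X\mapsto\tilde X$. Its value at $\eta$ is the $j$-th coefficient of the canonical form of $\eta+\psi(z)/z$. Since $\deg\tilde S_j\leq d_j(1+\epsilon)<d_j+1/m$, this coefficient has a pole of order at most $d_j$. So $\eta+\psi(z)/z$ has a regular singularity, and $\eta$ has irregular part $\psi$. Finally, $\chi$ is obtained from $\eta$ by adding $p_{-1}^\fg-p_{-1}^\fl$. It is thus a connection for a parabolic subgroup, with Levi quotient $\eta$.
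\end{proof}

\begin{lem}\label{l:lift}
Assume $L=T$. For each homogeneous $\xi\in\cL^0$ there is $\zeta_\xi\in\fZ$ with $\zeta_\xi-\tilde\xi\in\hU_{<\deg\xi}$. It is a finite sum of modes of elements of $\fz$.
\end{lem}
\begin{proof}
Write $\xi=Xt^a$. By Lemmas \ref{l:isometry} and \ref{l:dense}, there is $B\in\fz\otimes\bE$ with $\deg(B-\tilde X)<1+\epsilon$ in $\sV$. Take $\zeta_\xi=B[-a-1]$ and apply Lemma \ref{l:modes}.
\end{proof}

\section{Existence of types}\label{s:types}
\subsection{Extending a character}
Let $H\subset P$ be a compact open subgroup. Let $\fn\subset\fn'$ be the Lie algebras of two open normal pro-unipotent subgroups of $H$, with $\fn'/\fn$ abelian. Let $\phi$ be a character of $\fn'$ whose restriction to $\fn$ is $H$-invariant. Then $H$ acts on the affine space $\Xi$ of characters of $\fn'$ that agree with $\phi$ on $\fn$.

\begin{lem}\label{l:fourier}\mbox{}
\begin{itemize}
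\item[(i)] If $M$ contains $(\fn,\phi)$, it contains $(\fn',\phi')$ for some field-valued point $\phi'$ of $\Xi$.
\item[(ii)] If the orbit of $\phi$ is closed, with stabilizer $H'$, then $\Ind_{H'}^H\cC^{\fn',\phi}\to\cC^{\fn,\phi}$ has a continuous $H$-equivariant right adjoint.
\end{itemize}
\end{lem}
\begin{proof}
The Fourier transform \cite[\S5.1]{Be} makes $\cC^{\fn,\phi}$ an $H$-equivariant module over $(D(\Xi),\otimes^!)$. Its fiber at $\phi'$ is $\cC^{\fn',\phi'}$, and the $!$-fiber functor is $\Av^{\fn',\phi'}$. This gives (i). An equivariant module over $D(H/H')$ is induced from its fiber. So the functor in (ii) is the inclusion of the objects supported on the orbit, and its right adjoint is $!$-restriction.
\end{proof}

\subsection{Passing to a smaller Levi subgroup}\label{ss:step}
Let $s\in\frac1m\bZ$ be positive, and let $(g,\psi)$ be a polar datum with $\psi_a=0$ for $a>-s$. Put $\psi^\circ=\psi-\psi_{-s}t^{-s}$. Its centralizer $L^\circ$ has Lie algebra $\fl\oplus\fg^s$. Let $\nu\in\cL^0_{-s}$ be nilpotent, and put $\phi=\psi+\nu$. For $a\in\frac1m\bZ$ with $s/2<a\leq s$, set
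\[
\fm_a=\cL^0_{\geq s}\oplus\cL^s_{\geq a}\oplus\bigoplus_{r>s}\cL^r_{>r/2},\qquad
\fu_a=\cL^0_{>0}\oplus\cL^s_{>s-a}\oplus\bigoplus_{r>s}\cL^r_{\geq r/2}.
\]
We have $\fu_s=\fu(\psi^\circ)$. For the smallest value $a_0$ of $a$, we have $\fm_{a_0}=\fj_{s-1/m}(\psi)$ and $\fu_{a_0}=\fu(\psi)$.

The form $\phi([\ ,\ ])$ vanishes on $\cL^r_b\times\cL^{r'}_{b'}$ unless $r=r'$ and $b+b'\leq\max(r,s)$. For $r\geq s$ it pairs $\cL^r_b$ perfectly with $\cL^r_{r-b}$. With \eqref{e:bracket} this gives, for $a^+=a+1/m$,
\begin{equation}\label{e:step}
\phi([\fu_a,\fm_a])=0,\qquad[\fu_{a^+},\fm_a]\subset\fm_{a^+}\ \ (a<s),\qquad[\fu_{a_0},\fm_{a_0}\oplus\fq(0)]\subset\fm_{a_0}.
\end{equation}
So Lemma \ref{l:fourier} applies to each of the following inclusions.
\begin{itemize}
\item[(a)] The inclusion $\fj_s(\psi^\circ)\subset\fm_s$, which depends only on $\psi^\circ$. Here $\Xi=\psi^\circ+(\cL^0\oplus\cL^s)_{-s}$, and $H(\psi^\circ)$ acts through $(L^\circ)^\theta$. If $\nu=0$, the orbit of $\phi$ is closed because $\psi_{-s}$ is semisimple \cite{Vi}, and the stabilizer is $L^\theta\exp\fu_s$.
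\item[(b)] The inclusion $\fm_{a^+}\subset\fm_a$ for $a<s$. By \eqref{e:step}, for $Y\in\fu_{a^+}$ the element $\exp Y$ sends $\phi$ to $\phi-\phi([Y,\cdot\,])$. So $\exp\fu_{a^+}$ is transitive on $\Xi$, with stabilizer $\exp\fu_a$.
\item[(c)] The inclusion $\fm_{a_0}\subset\fm_{a_0}\oplus\ell$, for any $\ell\subset\fq(0)$ isotropic for $\phi([\ ,\ ])$. In the same way, $\exp\fu_{a_0}$ is transitive on $\Xi$. If $\ell$ is Lagrangian, the stabilizer is $\exp(\fj_0(\psi)\oplus\ell)$.
\end{itemize}

\subsection{Exhaustion}
\begin{prop}\label{p:exhaust}
Every nonzero $M\in\cC$ contains a polar datum defined over some $k$.
\end{prop}
\begin{proof}
Say that $(g,\psi,s)$ \emph{occurs} if $s\in\bQ_{\geq0}$, if $\psi_a=0$ for $a\geq-s$, and if $M$ contains $(\fj_s(\psi),\psi)$. The triple $(1,0,s)$ occurs for large $s$. The next two claims show that some triple with $s=0$ occurs.

\emph{Claim 1}: There is an integer $C$, depending only on $G$, such that if $(g,\psi,s)$ occurs, then so does some $(g',\psi,s')$ with $s'\leq s$ and $Cs'\in\bZ$.

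Let $S$ be a maximal torus of $L^\theta$. For $y\in X_*(S)_\bQ$, the element $t^yg$ is a frame. In it, the weight $\mu$ subspace of $\cL_a$ acquires the exponent $a+\mu(y)$, and $\psi$ is unchanged. Consider the polyhedron of pairs $(y,s')$ defined by $s'\geq0$ and
\[
a+\mu(y)\leq s'\ \text{ for the weights of }\cL^0_{\leq s},\qquad a+\mu(y)\leq r/2\ \text{ for the weights of }\cL^r_{\leq r/2},\ r>0.
\]
It contains $(0,s)$. At each rational point with $s'\leq s$, the new $\fj_{s'}$ lies in the old $\fj_s$, so $(t^yg,\psi,s')$ occurs. We take $s'$ minimal.

The centralizer of $S$ in $L$ is a $\theta$-stable maximal torus \cite[\S\S7--8]{St}, which we may call $T$. Then $\theta^{|W|}\in T^\theta$, and the norm map shows that $|W|$ kills $T^\theta/S$. So $\theta^{|W|^2}\in S$. After a translation of $y$, the constant terms of the inequalities therefore lie in $\frac12|W|^{-2}\bZ$. Their linear parts belong to a finite list, since $S$ is the neutral component of $T^w$ for some $w\in W$. Cramer's rule bounds the denominator of the minimum.

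\emph{Claim 2}: If $(g,\psi^\circ,s)$ occurs with $s>0$, then a triple with smaller $s$ occurs.

Enlarge $m$ so that $ms\in\bZ$. By Lemma \ref{l:fourier}(i) and (a), $M$ contains $(\fm_s,\phi)$ with $\phi=\psi^\circ+Xt^{-s}$ for some $X\in\fl^\circ$. The Jordan decomposition of $X$ gives $\phi=\psi+\nu$ as in \S\ref{ss:step}. By the graded Jacobson--Morozov theorem, there is a cocharacter $\lambda$ of $L^\theta$ for which $\nu$ lies in positive weight. The positive weight part $\ell$ of $\fq(0)$ is isotropic for $\phi([\ ,\ ])$. Apply Lemma \ref{l:fourier}(i) to (b) and (c), and use transitivity to adjust the frame each time. We find that $M$ contains $(\fm_{a_0}\oplus\ell,\phi)$.

Now pass to the frame $t^{\delta\lambda}g$, with $\delta>0$ small and rational. The new $\fj_{s-\delta/2}(\psi)$ lies in $\fm_{a_0}\oplus\ell$. It meets the old $\cL^0_s$ only in weights $\geq0$, so $\nu$ vanishes on it. Hence $(t^{\delta\lambda}g,\psi,s-\delta/2)$ occurs.
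\end{proof}

\begin{cor}\label{c:types}
A nonzero module with central character $\chi$ contains a polar datum, and each polar datum that it contains has the irregular class of $\chi$.
\end{cor}
\begin{proof}
The center acts on $\Ext^*(\Ind_{\fj_0}^{\hg}\psi,M_k)$ in the same way through either argument. Now apply Propositions \ref{p:exhaust} and \ref{p:support}.
\end{proof}

\section{Equivariant modules for an irreducible connection}\label{s:modules}
From now on we are in the setting of \S\ref{ss:corr}. Put $\cO=\cC^{\fk,\psi}$ and $\fs=\cL^0$. Ellipticity gives $\fs_0=0$. We have $\fk=\fs_{>0}\oplus\Lambda$, where $\Lambda=\fk\cap\fq$ is Lagrangian for $\omega$.

\subsection{Filtered modules}
Call an increasing filtration on $M\in\cO^\heartsuit$ \emph{admissible} if it is exhaustive, bounded below, and satisfies $\hU_{\leq e}F_d\subset F_{d+e}$. A functorial example is the \emph{canonical filtration}
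\[
F_dM=\{x\in M\mid\hU_{<-d}\,x=0\}.
\]
It vanishes for $d<0$. It is exhaustive because monomials in $\tilde\fj_0$ of very negative degree kill any given vector.

By \eqref{e:weyl}, for any admissible filtration $\fq$ acts on $\gr M$ through the Weyl algebra of $\omega$, and $\fs$ acts centrally. Each vector is killed by almost all monomials in a homogeneous basis of $\Lambda$. So the algebraic Stone--von Neumann theorem gives
\begin{equation}\label{e:fock}
\gr M=\Sym(\fq/\Lambda)\otimes(\gr M)^\Lambda.
\end{equation}

\begin{prop}\label{p:morita}
The algebra $A$ equals $\End(\bV)$ and is a polynomial ring. The functor $N\mapsto N\otimes_A\bV$ is an equivalence from $A$-modules to the objects of $\cO^\heartsuit$ killed by $I$.
\end{prop}
\begin{proof}
Filter $\bV$ by $\hU_{\leq d}v$, where $v$ is the generator. Then $(\gr\bV)^\Lambda=\Sym(\fs_{<0})$. Endomorphisms of $\bV$ are $(\fk,\psi)$-eigenvectors, whose symbols lie in this space. By Lemma \ref{l:lift}, $\End(\bV)$ is thus the polynomial ring on the $\zeta_\xi$, for $\xi$ in a homogeneous basis of $\fs_{<0}$. For $\xi\in\fs_{>0}$, the element $\zeta_\xi$ has negative degree, so it lies in $I$.

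Every nonzero object of $\cO^\heartsuit$ has a $(\fk,\psi)$-eigenvector. So it remains to prove that $\bV$ is projective among the objects killed by $I$. Let $0\to M'\to M\to\bV\to0$ be a nonsplit extension of such objects, and give $M'$ the canonical filtration. Choose a lift $v'$ of $v$ and a number $d$ with
\[
\tilde Xv'\in F_{d+\deg X}M'\quad\text{for all homogeneous }X\in\fk.
\]
Since the extension does not split, $d\geq0$. We choose $(v',d)$ with $d$ minimal.

Put $F_eM=F_eM'+\hU_{\leq e-d}v'$. Ordering monomials with $\fk$ on the right shows that $F_eM\cap M'=F_eM'$. So $\gr M$ is an extension of $\gr\bV$, shifted by $d$, by $\gr M'$. By \eqref{e:fock}, we can change $v'$ by an element of $F_dM'$ so that $\Lambda$ kills its symbol. Each $\xi\in\fs_{>0}$ kills all of $\gr M$, since $\zeta_\xi$ kills $M$. The new lift therefore admits a smaller $d$, a contradiction.
\end{proof}

\subsection{Intertwining}
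The following is the analog of the intertwining property of Yu's types. It holds over any $k$.

\begin{lem}\label{l:intertwine}\mbox{}
\begin{itemize}
\item[(i)] Every element of $\psi+\fk^\perp$ is $K^+$-conjugate to an element of $\psi+\fs_{>0}$.
\item[(ii)] Let $h\in LG(k)$. If $\psi$ and $\Ad_h\psi$ agree on $\fk\cap\Ad_h\fk$, then $h\in K(k)$.
\end{itemize}
\end{lem}
\begin{proof}
(i): Suppose $\phi\in\psi+\fk^\perp$ vanishes on the part of $\fq$ of degree less than $j$. This holds for $j=0$. On the part of degree $j$ we have $\phi=\omega(X,\cdot\,)$ for some $X\in\Lambda$ of degree $-j$. If $Y\in\fq$ is homogeneous of degree at most $j$, then $[X,Y]\in\fk$ by \eqref{e:gain}. Since $\phi$ agrees with $\psi$ on $\fk$, we get from \eqref{e:psi}
\[
\phi(\Ad_{\exp(-X)}Y)=\phi(Y)-\psi([X,Y])=0.
\]
So we can increase $j$. The conjugations converge in $K^+$, and the limit lies in $\psi+(\fs\cap\fk^\perp)=\psi+\fs_{>0}$.

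(ii): The hypothesis says that $\psi+\fk^\perp$ meets $\Ad_h(\psi+\fk^\perp)$. By (i), after multiplying $h$ on both sides by $K^+$, we have $\Ad_h(\psi+x)=\psi+x'$ with $x,x'\in\fs_{>0}$. Both elements are regular in $\ft(\overline F)$, so $h$ normalizes $T$. Its image in $W$ fixes $\psi$, hence is trivial. Thus $h\in T(\overline F)$ and $\gamma(h)=w(h)$. The valuation of $h$ is $w$-invariant, so it is zero, and $h\in\Pi\exp\fs_{>0}$.
\end{proof}

\section{Exactness of convolution}\label{s:exact}
Let $\cX=LG/K^+$, and let $\cD(\cX)$ be the DG category of $D$-modules on it with the same twisting as before. Then $\Ind_{K^+}^{LG}\cO=\cD(\cX)\otimes\cO$, with its natural $t$-structure. The heart consists of twisted $D$-modules with a commuting action of $\hg$, whose local sections lie in $\cO^\heartsuit$. Let $\Phi^+:\cD(\cX)\otimes\cO\to\cC$ be convolution.

\subsection{Left exactness}
\begin{prop}\label{p:left}
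The functor $\Phi^+$ is left $t$-exact.
\end{prop}
\begin{proof}
Consider a coconnective object with support of finite type. The fiber of the map to its localization at the generic points of the support is a filtered colimit of coconnective objects with smaller support. By noetherian induction and right completeness, it suffices to treat the direct image of an object $\cE$ of the heart over the generic point of a subvariety $Z\subset\cX$.

Put $\kappa=\bC(Z)$ and $\cT=\mathrm{Der}_\bC(\kappa)$. Lift the generic point to $h\in LG(\kappa)$, and for $\partial\in\cT$ put $\xi_\partial=h^{-1}\partial h$. The map $\partial\mapsto\xi_\partial$ is injective modulo $\fk$. The convolution is the de Rham complex
\begin{equation}\label{e:dR}
\textstyle\bigwedge^\bullet\cT^*\otimes_\kappa\cE\,[\dim Z],
\end{equation}
in which $\partial$ acts by $\partial+\tilde\xi_\partial$ plus a scalar coming from the twisting. We show that it has cohomology only in the top degree.

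For this proof we perturb the degree. Choose a Lagrangian complement $\ell'$ to $\ell$, compatible with the decomposition by $r$. Give $\ell$ degree $-\epsilon/4$ and $\ell'$ degree $\epsilon/4$. Brackets still lower degree strictly, and \eqref{e:weyl} and \eqref{e:fock} remain valid. Now $\fk$ is exactly the part of negative degree. Filter $\cT$ by $\deg\partial:=\deg\xi_\partial$, which is positive.

We claim that the symbol of $\xi_\partial$ lies in $\fq$. Otherwise it has a nonzero component $Xt^a\in\fs_a$, with $a<0$. A component of $\xi_\partial$ in $\cL^r_b$ with $r>0$ then satisfies $r/2-b-\epsilon/4\leq\epsilon-a$, so $b>a$. Hence $\xi_\partial=Xt^a+$ higher powers of $t$. In a faithful representation, induction gives
\[
h^{-1}\partial^nh=X^nt^{na}+\text{higher powers of }t.
\]
The pole order of the left side is bounded independently of $n$, since $\partial$ acts only on coefficients. So $X$ is nilpotent, which is impossible for $0\neq X\in\ft$.

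Give $\cE$ the canonical filtration. By functoriality it is $\kappa$-linear and stable under $\cT$. The Maurer--Cartan equation
\[
\xi_{[\partial,\partial']}=\partial\xi_{\partial'}-\partial'\xi_\partial+[\xi_\partial,\xi_{\partial'}]
\]
shows that $\deg[\partial,\partial']<\deg\partial+\deg\partial'$. So \eqref{e:dR} is a filtered complex, and its associated graded is the Koszul complex of $\gr\cT$ acting on $\gr\cE$. By the claim, a basis of $\gr\cT$ acts by independent linear elements of $\Sym(\fq/\Lambda)\otimes\kappa$. They form a regular sequence by \eqref{e:fock}. The filtration is exhaustive and bounded below, so the result follows.
\end{proof}

\subsection{Right exactness}
\begin{prop}\label{p:right}
The functor $\Phi^+$ is right $t$-exact.
\end{prop}
\begin{proof}
It suffices to consider $\Phi^+(\cF\boxtimes\bV)=R\Gamma(\cX,\cF)$ for $\cF\in\cD(\cX)^\heartsuit$. This object is bounded below by Proposition \ref{p:left}, so we need only show that its higher cohomology vanishes.

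By \cite{AG}, the sections $\cM$ of the pullback of $\cF$ to $LG$ form a module over the chiral differential operators on $G$. In particular, $\cM$ has commuting left and right actions of $\hg$. We use the right action, for which $\cM$ is $(\fk,-\psi)$-equivariant. All our constructions apply to $-\psi$, and in this proof the notation refers to that datum. Since $LG$ is ind-affine, $R\Gamma(\cX,\cF)$ is the continuous cohomology of $\fk$ acting on $\cM$ through $X\mapsto\tilde X$.

Deform the level by $\hbar(\ ,\ )$, with $\hbar^2=0$. A lift $\zeta_\hbar$ of $\zeta\in\fZ$ defines a derivation $\delta=\hbar^{-1}[\zeta_\hbar,\cdot\,]$ of $\hU$. Changing the lift changes $\delta$ by an inner derivation. If $\zeta$ is a finite sum of modes of elements of $\fz$, there is an operator $\partial$ on $\cM$ with
\begin{equation}\label{e:inner}
[\partial,u]=\delta(u),\qquad u\in\hU.
\end{equation}
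This is the construction of \cite[\S5]{FG1}, which we recall. The left and right copies of $\fz$ in the chiral differential operators coincide. Lift an element of this common center once on each side, and divide the difference by $\hbar$. The modes of the result satisfy \eqref{e:inner}, because the left lift commutes with the right action.

Take $\zeta=\zeta_\xi$ with $\xi\in\fs_a$ and $a<0$. The deformed algebra is filtered if we give $\hbar$ degree $2\epsilon$. Lifting by ordered monomials, we arrange that $\zeta_\hbar-\tilde\xi$ has degree less than $\deg\xi$. For homogeneous $X$, the commutator $[\zeta_\hbar,\tilde X]$ then equals $\hbar a\langle\xi,X\rangle$ modulo degree less than $\deg\xi+\deg X$. With $e=\deg\xi-2\epsilon>0$, this says
\[
\delta(\tilde X)\equiv a\langle\xi,X\rangle\mod\hU_{<e+\deg X}.
\]
So $\delta$ raises degree by at most $e$. By \eqref{e:inner}, $\partial$ raises the canonical filtration of $\cM$ by at most $e$. On $\gr\cM$ its symbol satisfies $[\partial,X]=a\langle\xi,X\rangle$.

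Choose a homogeneous basis $x_i$ of the abelian Lie algebra $\gr\fk=\fs_{>0}\oplus\Lambda$. The symbols just constructed, together with elements of $\fq$, give operators $y_i$ on $\gr\cM$ with $[y_i,x_j]=\delta_{ij}$. Each $x_i$ is locally nilpotent, so it is surjective on the common kernel of any set of the other $x_j$. Hence the Koszul complex of $x_1,\dots,x_n$ on $\bigcap_{j>n}\ker x_j$ has no higher cohomology. Taking the union over $n$ gives $H^{>0}(\gr\fk,\gr\cM)=0$. The filtration on continuous cochains is exhaustive and bounded below, so $H^{>0}(\fk,\cM)=0$.
\end{proof}

\section{Proof of Theorem \ref{t:main}}\label{s:proof}
\subsection{Set up the proof}
Consider the $LG$-equivariant convolution functor
\[
\Phi:\cI=\Ind_K^{LG}\cO\longrightarrow\cC.
\]
Since $\Pi$ is finite, $\cI=(\cD(\cX)\otimes\cO)^\Pi$ and $\Phi(\cG)=\Phi^+(\cG)^\Pi$. So $\Phi$ is $t$-exact by \S\ref{s:exact}. We will show that it is fully faithful, and that its image contains every module killed by $I$.

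\subsection{Full faithfulness}
\begin{lem}\label{l:ff}
The functor $\Phi$ is fully faithful and has a continuous equivariant right adjoint $\Psi$. The $!$-fiber of $\Psi(M)$ at $h\in LG(k)$ is $\Av^{\fk,\psi}(h^{-1}M_k)$.
\end{lem}
\begin{proof}
For $s\in\frac1m\bZ_{\geq0}$, put $\psi^{(s)}=\sum_{a<-s}\psi_at^a$ and $H_s=H(\psi^{(s)})$. Let $\cC_s$ be the subcategory of $(\fj_s(\psi^{(s)}),\psi^{(s)})$-equivariant objects. For large $s$ we have $H_s=P$, and $\Phi$ is the composition
\[
\Ind_K^{LG}\cO\to\Ind_{H_0}^{LG}\cC_0\to\Ind_{H_{1/m}}^{LG}\cC_{1/m}\to\cdots\to\Ind_P^{LG}\cC_s\to\Ind_P^{LG}\cC\to\cC.
\]
Each arrow has a continuous equivariant right adjoint. For the last arrow this holds because $LG/P$ is ind-proper. For the one before it, the adjoint is averaging over a normal subgroup of $P$. For the others, apply Lemma \ref{l:fourier}(ii) to the steps of \S\ref{ss:step} with $\nu=0$, adjoining $L^\theta$ to the groups in (b) and (c). Step (c) gives the first arrow, and steps (a) and (b) give each of the rest. So $\Psi$ exists. It commutes with extension of scalars, and the formula for its fibers follows by adjunction.

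The objects $M\in\cO$, placed at the base point, generate $\cI$ under the action. So it suffices to check that the unit $M\to\Psi\Phi(M)$ is an isomorphism for these. At the base point it is the identity. At $h\notin K(k)$, the characters of $\fk$ and $\Ad_h^{-1}\fk$ disagree on the intersection, by Lemma \ref{l:intertwine}. Hence $\Av^{\fk,\psi}(h^{-1}M_k)=0$.
\end{proof}

\subsection{The essential image}
\begin{lem}\label{l:detect}
If $M\in\cC$ contains a polar datum of class $[\psi]$, then it contains an $LG(k)$-conjugate of $(\fk,\psi)$ for some $k$. In particular, $\Psi(M)\neq0$.
\end{lem}
\begin{proof}
By \S\ref{ss:corr}, $M$ contains a conjugate of $(\fj_0(\psi),\psi)$. Apply Lemma \ref{l:fourier}(i) to step (c), with $s=1/m$ and $\nu=0$.
\end{proof}

\begin{lem}\label{l:image}
Every smooth module $M$ killed by $I$ lies in the essential image of $\Phi$.
\end{lem}
\begin{proof}
Let $Q$ be the cone of $\Phi\Psi(M)\to M$, so that $\Psi(Q)=0$. Suppose $Q\neq0$. By Proposition \ref{p:exhaust}, it contains a polar datum $(g',\psi')$.

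The image of $\Phi$ is generated under colimits and shifts by the modules $\Gamma(\cX,\cF)$, which are killed by $I$. Since averaging is continuous, some module $M'$ killed by $I$ contains $(g',\psi')$. The nonzero space $\Ext^*(\Ind_{\fj_0(\psi')}^{\hg}\psi',M'_k)$ is killed both by $I$ and by the annihilator of its first argument. So $\Spec A$ meets the central support of that argument. As $\bV$ is a quotient of $\Ind_{\fj_0(\psi)}^{\hg}\psi$, Proposition \ref{p:support} gives $[\psi']=[\psi]$. This contradicts Lemma \ref{l:detect}.
\end{proof}

\subsection{End of the proof}
(i): The first assertion is in Proposition \ref{p:morita}. By Proposition \ref{p:support} and Lemma \ref{l:irr}, every $\bC$-point of $\Spec A$ is an oper on $\sigma$.

Conversely, let $\chi$ be an oper on $\sigma$. The module induced from $t^n\fg[\![t]\!]$ is free over the functions on opers with singularity of order at most $n$, see \cite{EF} and \cite[\S7]{FG2}. So there is a nonzero module with central character $\chi$. By Corollary \ref{c:types} and Lemma \ref{l:detect}, it contains a conjugate of $(\fk,\psi)$. Hence $\chi(I)=0$.

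(ii): The functor $\Phi$ is fully faithful, $t$-exact, and compatible with the action of $\fZ$. By Lemma \ref{l:image}, it is an equivalence between the objects killed by $I$ in the two hearts. The adjoint action of $\Pi$ on $\bV$ commutes with $A$. So by Proposition \ref{p:morita}, the functor $\cF\mapsto\cF\otimes_A\bV$ identifies objects of $\cD_\sigma^\heartsuit$ with an $A$-action with the objects of $\cI^\heartsuit$ killed by $I$. Finally, $\Phi(\cF\otimes\bV)=\Gamma(LG/K,\cF)$, so exactness gives
\[
\Phi(\cF\otimes_A\bV)=\Gamma(LG/K,\cF)\otimes_{A\otimes A}A.
\]
This completes the proof of Theorem \ref{t:main}. \qed

\section{Supercuspidal Langlands parameters}\label{s:app}
\subsection{}
We first deduce Conjecture \ref{c:FG} and its converse.

\begin{cor}\label{c:iff}
Let $\chi,\chi'$ be opers, and assume that the connection $\sigma$ underlying $\chi$ is irreducible. Then $\gmod_\chi$ and $\gmod_{\chi'}$ are equivalent, as categories with an $LG$-action of Harish-Chandra type, if and only if $\chi'$ has underlying connection $\sigma$.
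\end{cor}
\begin{proof}
If $\chi'$ lies over $\sigma$, both categories are equivalent to $\cD_\sigma^\heartsuit$. Conversely, an equivalence carries $\bV\otimes_A\bC_\chi$ to a nonzero $(\fk,\psi)$-equivariant module. This module receives a nonzero map from $\bV$, so $\chi'(I)=0$.
\end{proof}

The equivariant functors between the categories $\cD_\sigma$ see the isomorphisms of connections.

\begin{prop}
Let $\sigma,\sigma'$ be irreducible. The category of continuous $LG$-equivariant functors $\cD_\sigma\to\cD_{\sigma'}$ is zero if $\sigma\not\simeq\sigma'$, and is $\mathrm{QCoh}(\Aut(\sigma))$ if $\sigma=\sigma'$.
\end{prop}
\begin{proof}
Such functors are the $(K,\psi)$-equivariant objects of $\cD_{\sigma'}$. Their fiber at $h$ vanishes unless $\psi+\fk^\perp$ meets $\Ad_h(\psi'+\fk'^\perp)$. By Lemma \ref{l:intertwine}(i) this forces $[\psi]=[\psi']$, and hence $\sigma\simeq\sigma'$. If $\sigma=\sigma'$, these objects are supported at the base point by Lemma \ref{l:intertwine}(ii), so they form $\mathrm{Rep}(\Pi)$. The character group of $\Pi$ is $X_*(\check T)/(1-w)X_*(\check T)\simeq\check T^w=\Aut(\sigma)$.
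\end{proof}

\subsection{}
Finally we return to the setting of \cite[\S2]{CY}, with $t$ a coordinate at $\infty$. Let $P$ be the parahoric subgroup of a stable inner grading of order $m$, with Moy--Prasad subgroups $P(1)\supset P(2)$. Let $\phi$ be a stable functional on $P(1)/P(2)$, and $\Pi$ its stabilizer in the Levi subgroup of $P$. Let $\nabla^X$ be the $\theta$-connection of a stable vector $X$ matching $\phi$. We impose no condition on the Kac coordinates.

\begin{cor}
For every oper structure $\chi$ on $\nabla^X|_{D_\infty^\times}$, the $LG$-category $\gmod_\chi$ is equivalent to the category of $D$-modules on $LG/\Pi P(1)$ twisted by the critical level and by $\phi$.
\end{cor}
\begin{proof}
In the frame defined by the grading, $\phi=\psi_{-1/m}t^{-1/m}$, where $\psi_{-1/m}$ is regular semisimple and has the same image as $X$ in $\ft/W$. By \cite[\S4]{CY}, the connection $\nabla^X|_{D^\times_\infty}$ is irreducible with canonical form $\td-Xt^{-1/m}\td t/t$. So it has class $[\phi]$. All the $r_\alpha$ equal $1/m$, and the exponents of $\cL$ lie in $\frac1m\bZ$. Hence $\fq(0)=0$ and $K^+=P(1)$, and Theorem \ref{t:main} applies.
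\end{proof}

\end{document}
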